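\documentclass[11pt]{article}
\usepackage{times,amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{algorithm}{Algorithm}}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\cost}{cost}
\newcommand{\mlp}{\ensuremath{\mathsf{MLP}}}
\newcommand{\kmlp}{\ensuremath{k\text{-}\mathsf{MLP}}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\Time}{\mathsf{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\e}{\epsilon}
\newcommand{\sm}{\setminus}

\title{Improved Approximation Algorithms for Single- and Multi-Vehicle\\ Minimum Latency Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-vehicle minimum latency problem, $k$ vehicles start from given depots in a metric
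space and must visit all clients so that the sum of the arrival times is as small as possible.
We give randomized polynomial-time algorithms with approximation ratio $8.163$ for multiple
depots and $5.32$ for a single depot. These improve the ratios $8.497$ and $7.183$ of Post and
Swamy. For one vehicle we obtain the ratio $3.49$, below the ratio $3.59$ that Chaudhuri,
Godfrey, Rao and Talwar obtained in 2003.

The algorithms share a subroutine that finds one tree which, up to a $(1+\e)$ factor in length,
is as good as the best collection of rooted paths of a given total length. For a single depot we
divide such trees among the vehicles according to regret instead of length. For one vehicle we
round a configuration LP whose trees may omit the early part of the route, and we show that
independence between rounds pays for the clients missed in this way.
\end{abstract}

\section{Introduction}\label{intro}
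The \emph{minimum latency problem} (\mlp), also called the traveling repairman problem, asks for
a route from a depot through a set of clients that minimizes the total time the clients wait. It
is a basic model of customer-oriented routing and of searching a network. We study it in general
metrics, both for one vehicle and for a fleet.

An instance of \emph{multi-depot \kmlp} consists of a finite metric $(V,c)$ and depots
$r_1,\ldots,r_k\in V$, repetitions allowed. The other $n$ nodes are \emph{clients}. Vehicle $i$
leaves $r_i$ at time $0$ and moves at unit speed. The \emph{latency} of a client is the first time
at which some vehicle visits it, and the objective is the sum of the latencies. In
\emph{single-depot \kmlp} all depots are the same node $r$, and \mlp\ is the case $k=1$.

\paragraph{Our results and techniques.}
We give randomized polynomial-time algorithms whose expected cost is within the following factors
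of the optimum.
\begin{center}
\begin{tabular}{lll}
Problem & Previous ratio & This paper\\ \hline
multi-depot \kmlp & $8.497$ \cite{PS} & $8.163$ (Theorem~\ref{multithm})\\
single-depot \kmlp & $7.183$ \cite{PS} & $5.32$ (Theorem~\ref{kmlpthm})\\
\mlp & $3.592$ \cite{CGRT} & $3.49$ (Theorem~\ref{mlpthm})
\end{tabular}
\end{center}
To our knowledge, the last line is the first improvement for \mlp\ in general metrics since 2003;
see~\cite{GHK} for a recent account. One would like multi-depot \kmlp\ to have the same ratio as
\mlp. We do not prove this, and our gain for multiple depots is modest. The obstacle for our
method is that it controls the total length of a tree, and not the share of it that each depot
must serve.

The common tool is Theorem~\ref{treethm}. Given a budget $B$, it finds a tree of length at most
$(1+\e)B$ that collects as much prize as any collection of rooted paths of total length $B$. It can
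also take account of a second edge cost. Post and Swamy~\cite{PS} match such a collection with a
convex combination of two trees, and the lengths of these two trees may be far from $B$. We use their
prize-collecting algorithm inside a local search to obtain a single tree.

For multiple depots (Section~\ref{multi}) we round the configuration LP of~\cite{PS}, with one change:
each vehicle draws its own random geometric sequence of time scales. A client then receives its
chances of being visited at a steady rate instead of in batches.

For a single depot (Section~\ref{kmlp}) we find a tree of length about $kt$ at time scale $t$ and split
it among the vehicles. In~\cite{PS} each part is bounded by a tour of length $4t$. We cut the Euler tour
into parts of equal \emph{regret}, which is the distance traveled minus the progress made away from
the depot. A client at distance $D$ is then reached after expected time $D+t$. The second edge cost in
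Theorem~\ref{treethm} keeps the average distance of the tree from the depot near $t/2$, as it is for
the optimal routes, and this reduces the expected tour length to $3t$.

For one vehicle (Section~\ref{mlp}) the standard approach compares round $j$ with the whole optimal
route up to time $t_j$, so it pays for the early part of that route repeatedly. In every other round we
leave out the part before $t_{j-2}$ or $t_{j-3}$. The vehicle can do so because it can finish a round at any
node of its tree at no extra expected cost. A client whose LP latency is concentrated loses nothing. A
client whose LP latency is spread out may be missed, but it has already had several independent
chances of being visited, and these essentially offset the loss.

\paragraph{Related work.}
Blum et al.~\cite{Blum} obtained the first constant ratio for \mlp\ by concatenating tours. Goemans and
Kleinberg~\cite{GK} used random geometric scales and random tour directions, as we do throughout. Their
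analysis loses a factor $\mu^*\approx3.5911$, the root of $\mu\ln\mu=\mu+1$, on top of the loss in finding
trees. Chaudhuri et al.~\cite{CGRT} removed the latter loss by comparing trees with paths. Archer and
Blasiak~\cite{AB} obtained $3.03$ on tree metrics, and approximation schemes are now known for trees and
for Euclidean space of fixed dimension~\cite{Sitters,SD}. For fleets, the algorithms of Fakcharoenphol
et al.~\cite{FHR} and Chekuri and Kumar~\cite{CK}, combined with~\cite{CGRT}, give $8.497$ for one depot
and $12$ for several. The closest work to ours is that of Post and Swamy~\cite{PS}, who improved both.

Several of our ingredients have earlier sources. Configuration LPs for latency, and the method of
solving them, are due to Chakrabarty and Swamy~\cite{CS}. Guessing a few nodes of the optimal solution
follows Arora and Karakostas~\cite{AK06}. The case of Theorem~\ref{treethm} with one path and no second
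cost is credited in~\cite{PS} to~\cite{CGRT}; our proof does not use it. Our price update is in the style
of Dinkelbach~\cite{Din}. Cutting a path by regret appears in Friggstad and Swamy~\cite{FS}, and averaging
over the cuts of a tour in Haimovich and Rinnooy Kan~\cite{HR}. The division of time into phases with a
constant number of scales is due to Sitters~\cite{Sitters}. The tail estimate in Section~\ref{multi} is of
the kind used for min-sum set cover by Bansal et al.~\cite{BBFT}.

\section{Preliminaries}\label{prelim}
Throughout, $\e>0$ is a small rational constant, $O(\cdot)$ hides absolute constants, and running times
are polynomial for fixed $\e$. We prove ratios of the form $\alpha+O(\e)$, with $\alpha$ strictly below the
value stated in the table.

We first pass to an unweighted graph by standard rounding~\cite{AK03}. Let
$\Delta=\max_v\min_i c_{r_iv}$, which we may assume is positive. Serving each client by a round trip from
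its nearest depot shows that the optimum lies between $\Delta$ and $2n^2\Delta$. Delete the edges longer than
$2n^2\Delta$ and put $\eta=\e\Delta/n^2$. Replace each remaining edge $uv$ by a path of
$M\max\{1,\lceil c_{uv}/\eta\rceil\}$ unit edges, where $M$ is a sufficiently large constant depending on $\e$.
In the original units, this raises the optimum by at most $n^2\eta=\e\Delta$. Walks in the new graph $H$
can be shortcut to routes that are no worse.

From now on we work in $H$, which has polynomial size. Routes are walks, and may stand still. We write $|F|$
for the number of edges of a subgraph $F$. Fix an optimal solution, with latencies $\ell_v\geq M$ and cost
$\OPT\geq nM$, and let $N(t)=|\{v:\ell_v>t\}|$. Let $\Time$ be a polynomially bounded integer that bounds
every $\ell_v$ and the length of each round-trip route above. We call these the \emph{fallback routes}.

If $U$ is uniform on $[0,1)$, $g>1$, $h>0$ and $f\geq0$, then a change of variables gives
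\begin{equation}\label{offset}
\E\sum_{j\geq0}f(hg^{j+U})=\frac1{\ln g}\int_h^\infty f(s)\,\frac{ds}{s}.
\end{equation}
Since $N$ is nonincreasing and $\int_0^\infty N(s)\,ds=\OPT$, it follows that
\begin{equation}\label{scales}
hg^{j+U}\leq t_j\leq(1+\e)hg^{j+U}\ \text{ for all }j
\quad\Longrightarrow\quad
\E\sum_{j\geq0}t_jN(t_j)\leq\frac{1+\e}{\ln g}\cdot\OPT.
\end{equation}
Our algorithms use $U$ only through polynomially bounded integers, so sampling it to polynomially many
bits has a negligible effect.

The next lemma turns a tree into a walk. For $s=s'$ it is the usual Euler tour in a random direction.

\begin{lemma}\label{walk}
Let $s,s'$ be nodes of a tree $T$. There is a random walk from $s$ to $s'$ that visits all of $T$, has length
at most $3|T|$ and expected length $2|T|$, and first reaches each node after expected time at most $|T|$.
\end{lemma}
\begin{proof}
Let $Q$ be the $s$--$s'$ path in $T$. Let $R$ be an $s$--$s'$ walk that uses each edge of $Q$ once and every
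other edge of $T$ twice; it has length $2|T|-|Q|$. With probability $\frac12$ follow $R$. Otherwise follow $Q$,
then $R$ backwards, then $Q$ again, for a length of $2|T|+|Q|$. A node at position $x$ on $R$ is visited at
time $x$ in the first case and at time $2|T|-x$ in the second.
\end{proof}

We use the following result, which rests on the arborescence packings of Bang-Jensen et al.~\cite{BFJ}.

\begin{theorem}[{Post and Swamy~\cite[Theorem 3.2 and its proof]{PS}}]\label{pcthm}
Given a graph with a root, nonnegative edge costs and nonnegative node penalties, one can compute in
polynomial time a tree containing the root with the following property. Its cost plus the penalty of the
nodes it misses is at most the same quantity for any collection of walks starting at the root.
\end{theorem}

\section{Budgeted trees and collections of paths}\label{trees}
Consider a graph with unit-length edges and a root $r$. Its nodes have rational \emph{prizes} $\pi_v\geq0$
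and its edges have rational \emph{tolls} $\nu_e\in[0,\bar\nu]$. For a subgraph $F$ let
$\val(F)=\pi(V(F))-\nu(E(F))$. The value of a collection of walks counts the prize of each visited node
once, and each toll once per traversal.

\begin{theorem}\label{treethm}
Given an integer $B\geq0$, a rational $W$ and a set $Z_0$ of at most two nodes, a polynomial-time algorithm
either fails or returns a tree $T$ containing $r$ and $Z_0$ with
\[
|T|\leq(1+\e)B\qquad\text{and}\qquad\val(T)\geq W-\e B\bar\nu.
\]
It does not fail if some collection $\Pc$ of walks from $r$, of total length at most $B$, visits $Z_0$ and has
$\val(\Pc)\geq W$.
\end{theorem}

The algorithm can check its output, so we assume that $\Pc$ exists. It suffices to prove both bounds with
$O(\e)$ in place of $\e$, for $\e\leq\frac13$. If $B<4/\e^3$, we enumerate all trees with at most $B$ edges; a
spanning tree of the union of $\Pc$ is among them. Otherwise put
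\[
\delta=\lfloor\e^3B/4\rfloor,\qquad L=\lceil\e B\rceil,\qquad B'=(1+2\e)B,\qquad W'=W-\e B\bar\nu.
\]

Let $Z$ consist of $r$, $Z_0$ and the nodes at positions $\delta,2\delta,\ldots$ on the walks of $\Pc$. Then
$|Z|\leq B/\delta+3=O(\e^{-3})$, so we can try all possibilities for $Z$. Every node of $\Pc$ is within
distance $\delta$ of $Z$, and we delete all nodes that are not. Also, $Z$ becomes connected if we join its
pairs at distance at most $\delta$. This has the following consequence.
\begin{equation}\label{connect}
\text{A forest containing $Z$, with $p$ components, extends to a tree by at most $\delta(p-1)$ edges.}
\end{equation}
Indeed, while there are several components, either one of them avoids $Z$ or two nodes of $Z$ at distance at
most $\delta$ lie in different components. In both cases a path of length at most $\delta$ joins two components.

Every tree can be split into edge-disjoint subtrees, which we call \emph{pieces}, such that each has at most
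$2L$ edges and all but at most one have at least $L$. To see this, take a deepest node with at least $L$
edges below it, remove branches at this node until at least $L$ edges have been removed, and repeat.

We maintain a tree $T\supseteq Z$ with $|T|<B'$. By \eqref{connect} we can start with at most $B+2\delta<B'$
edges. If $\val(T)\geq W'$ we are done. Otherwise define
\[
\lambda=\frac{W'-\val(T)}{B'-|T|}>0,\qquad\score(F)=\val(F)-\lambda|F|,
\]
so that $\score(T)=W'-\lambda B'$. The main step shows that replacing one piece improves the score.

\begin{lemma}\label{exchange}
We can efficiently find a tree $T'\supseteq Z$ that contains all but at most $2L$ edges of $T$ and has
$\score(T')\geq\score(T)+\lambda\e^2B/2$.
\end{lemma}
\begin{proof}
Give edge $e$ the cost $\nu_e+\lambda$. Split $T$ into $p\leq B'/L+1\leq2/\e$ pieces; if $T=\{r\}$, it is its
own piece. Note that $\delta p^2\leq\e B$. For a piece $X$, let $F_X$ be the union of $r$ and the other pieces,
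and let $U_X=V(T)\sm V(F_X)$. The sets $U_X$ are disjoint, and $F_X$ has at most $p$ components.

For each $X$, contract $V(F_X)$ into a root and apply Theorem~\ref{pcthm}. Use the prizes as penalties, except
that nodes of $Z$ get a prohibitively large penalty. Add the resulting edges to $F_X$, which creates no new
component, and apply \eqref{connect}. Call the resulting tree $T_X$.

To bound its score, cut the walks of $\Pc$ into fragments at every visit to $V(T)$. Assign each fragment that
ends in $U_X$ to $X$, and assign the remaining fragments arbitrarily. Since $r\notin U_X$, a fragment that
starts in $U_X$ is preceded by a fragment assigned to $X$. Hence the fragments $\Pc_X$ assigned to $X$
concatenate into walks that start in $F_X$. They visit all of $Z\cap U_X$, so $T_X$ contains $Z$, and
Theorem~\ref{pcthm} gives
\[
\score(T_X)-\score(T)\ \geq\ \cost(X)-\pi(U_X)+\pi\bigl(V(\Pc_X)\sm V(F_X)\bigr)-\cost(\Pc_X)
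-\delta p(\lambda+\bar\nu).
\]
Let $K=V(T)\sm\bigcup_XU_X$. Every node of $V(\Pc)\sm K$ lies in $V(\Pc_X)\sm V(F_X)$ for some $X$. So the
prize terms, summed over $X$, are at least
$\pi(V(\Pc))-\pi(K)-\sum_X\pi(U_X)=\pi(V(\Pc))-\pi(V(T))$. Therefore
\[
\sum_X\bigl(\score(T_X)-\score(T)\bigr)\ \geq\ (W-\lambda B)-\score(T)-\e B(\lambda+\bar\nu)\ =\ \lambda\e B.
\]
The best of the $p\leq2/\e$ trees $T_X$ is the required $T'$.
\end{proof}

The next lemma handles a step that overshoots the budget. Its proof is in Appendix~\ref{app-trim}.

\begin{lemma}\label{trim}
If the tree $T'$ of Lemma~\ref{exchange} has $\val(T')\geq W'$, then we can efficiently find a tree containing
$Z$ with at most $(1+O(\e))B$ edges and value at least $W-O(\e)B\bar\nu$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{treethm}]
Apply Lemma~\ref{exchange}. If $\val(T')\geq W'$, finish with Lemma~\ref{trim}. Otherwise
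\[
0<W'-\val(T')\leq\lambda\bigl(B'-|T'|-\e^2B/2\bigr).
\]
Thus $|T'|<B'$, and replacing $T$ by $T'$ multiplies $\lambda$ by at most $1-\e^2/4$. Every value of $\lambda$
is a positive rational of polynomial bit length, determined by the current tree. So there are only
polynomially many iterations.
\end{proof}

\section{Configuration LPs}\label{lps}
Two of our algorithms use LPs of the following form. There is a set $\Oc$ of \emph{options}, which describe
when and by whom a client is served, with rational costs $\kappa_o\geq0$. There is also a list of
\emph{windows}. A window $\omega$ has a root $r_\omega$, an integer budget $B_\omega$, a set $Z_\omega$ of at
most two required nodes, and a set $\Oc_\omega\subseteq\Oc$. The numbers of options and windows are polynomial.
Let $\Pc_\omega$ be the set of walks from $r_\omega$ of length at most $B_\omega$ that visit $Z_\omega$. With
$v$ indexing clients, the LP is
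\begin{alignat*}{2}
\min\quad\sum_{v,o}\kappa_ox_{v,o}\qquad\text{s.t.}\qquad\sum_ox_{v,o}&=1&\qquad&\forall v
\tag{LP$_\Pc$}\label{lp}\\
\sum_{P\in\Pc_\omega}z_{\omega,P}&\leq1&&\forall\omega\\
\sum_{P\in\Pc_\omega:\,v\in P}z_{\omega,P}&\geq\sum_{o\in\Oc_\omega}x_{v,o}&&\forall v,\omega\\
x,z&\geq0.
\end{alignat*}
Let $\OPT_\Pc$ be its optimal value. In the \emph{tree version} (LP$_\Tc$), the set $\Pc_\omega$ is replaced by
the set $\Tc_\omega$ of trees that contain $r_\omega$ and $Z_\omega$ and have at most $(1+\e)B_\omega$ edges.
Using Theorem~\ref{treethm} as a separation routine for the dual, as in~\cite{CS,PS}, gives the following
lemma. The details are in Appendix~\ref{app-lp}.

\begin{lemma}\label{lpsolve}
If \eqref{lp} is feasible, we can compute in polynomial time a feasible solution to \textup{(LP$_\Tc$)} of cost
at most $\OPT_\Pc$.
\end{lemma}

\section{\boldmath An LP-rounding $8.163$-approximation algorithm for multi-depot \kmlp}\label{multi}

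\begin{theorem}\label{multithm}
There is a randomized polynomial-time $8.163$-approximation algorithm for multi-depot \kmlp.
\end{theorem}

We use one option and one window for each pair $(i,t)$ with $1\leq i\leq k$ and $1\leq t\leq\Time$. Option
$(i,t)$ costs $t$. Window $(i,t)$ has root $r_i$, budget $t$, no required nodes, and options
$\{(i,t'):t'\leq t\}$. This is the first configuration LP of~\cite{PS}, and $\OPT_\Pc\leq\OPT$.

\medskip\hrule
\begin{algorithm}\label{multialg}
Let $(x,z)$ be the solution given by Lemma~\ref{lpsolve}, and let $g=1.635$. Each vehicle $i$ acts
independently, as follows.
\begin{enumerate}[label=M\arabic*.,itemsep=0pt]
\item Draw $U_i$ uniformly from $[0,1)$.
\item For each \emph{scale} $t=g^{j+U_i}\leq\Time^2/\e$, $j=0,1,\ldots$, draw a tree from the distribution $z$ of
window $(i,\min\{\lfloor t\rfloor,\Time\})$. Any leftover probability goes to the tree $\{r_i\}$. Traverse the
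tree from $r_i$ to $r_i$ using Lemma~\ref{walk}.
\item Follow the fallback route.
\end{enumerate}
\end{algorithm}
\hrule

\paragraph{Analysis.}
Put $a=1/\ln g$, so $a>2$. We first show that the scales of one vehicle are at least as good as a Poisson
process of the same intensity.

\begin{lemma}\label{poisson}
Let $y:(0,\infty)\to[0,1]$ be nondecreasing and zero on $(0,1)$, and let $U$ be uniform on $[0,1)$. For every
$t>0$,
\[
\E\prod_{j\geq0:\,g^{j+U}\leq t}\bigl(1-y(g^{j+U})\bigr)\leq\exp\Bigl(-a\int_0^ty(s)\,\frac{ds}s\Bigr).
\]
\end{lemma}
\begin{proof}
For $m\geq0$ let $u_m=y(t/g^m)$. The interval $(t/g^{m+1},t/g^m]$ contains exactly one point $g^{j+U}$ with
$j\in\mathbb Z$. Write the value of $y$ there as $u_{m+1}+\delta_m$, where $0\leq\delta_m\leq u_m-u_{m+1}$. Only
finitely many of these numbers are nonzero. The sum $\sigma=\sum_{m'>m}\delta_{m'}$ is at most $u_{m+1}$, and hence
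\[
(1-\sigma)(1-u_{m+1}-\delta_m)\leq(1-u_{m+1})(1-\sigma-\delta_m).
\]
By downward induction on $m$, the product in the lemma is at most $(1-\sum_m\delta_m)\prod_m(1-u_{m+1})$. The
$u_m$ are deterministic, so its expectation is at most $\exp\bigl(-\E\sum_m(u_{m+1}+\delta_m)\bigr)$. Now apply
\eqref{offset}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{multithm}]
Fix a client $v$. Let $\zeta$ be a random time that equals $t$ with probability $\sum_ix_{v,(i,t)}$, so that
$\E\zeta$ is the contribution of $v$ to the LP cost. Imagine that step M2 continues forever, and let $t_v$ be the
smallest scale at which some vehicle draws a tree containing $v$.

At scale $s$, vehicle $i$ draws such a tree with probability at least $y_i(s)=\sum_{t\leq s}x_{v,(i,t)}$, and
$\sum_iy_i(s)=\Pr[\zeta\leq s]$. Independence of the vehicles, Lemma~\ref{poisson} and Jensen's inequality give
\[
\Pr[t_v>t]\leq\exp\Bigl(-a\int_0^t\Pr[\zeta\leq s]\,\frac{ds}s\Bigr)
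=\exp\bigl(-a\E\max\{0,\ln(t/\zeta)\}\bigr)\leq\E\min\{1,(\zeta/t)^a\}.
\]
Integrating over $t$ yields $\E t_v\leq\frac a{a-1}\E\zeta=\E\zeta/(1-\ln g)$.

Condition on the scales and trees. If $t_v\leq\Time^2/\e$, then by Lemma~\ref{walk} the vehicle that draws $v$ at
scale $t_v$ reaches it after expected time at most
\[
(1+\e)\bigl(t_v+2t_v/g+2t_v/g^2+\cdots\bigr)=(1+\e)\frac{g+1}{g-1}\,t_v.
\]
The case $t_v>\Time^2/\e$ has probability at most $(\e/\Time)^2$ and gives latency $O(\Time^2/\e)$, so it
contributes $O(\e)$. Summing over $v$, the ratio is $\frac{g+1}{(g-1)(1-\ln g)}+O(\e)<8.1628+O(\e)$.
\end{proof}

\section{\boldmath A $5.32$-approximation algorithm for (single-depot) \kmlp}\label{kmlp}
Let $D_v$ be the distance from $r$ to $v$ in $H$. The \emph{direct-distance bound} $\sum_vD_v$, summed over
clients, is at most $\OPT$.

\begin{theorem}\label{kmlpthm}
For single-depot \kmlp, we can compute in randomized polynomial time a solution of expected cost at most
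$4.32\cdot\OPT+\sum_vD_v\leq5.32\cdot\OPT$.
\end{theorem}

For an edge $e=uv$ put $\rho_e=D_u+D_v$. For a tree $T$ let $\rho(T)=\sum_{e\in T}\rho_e$, and let $n(T)$ be the
number of clients outside $T$. The algorithm uses two lemmas, proved below. The first divides a tree among the
vehicles, and the second finds a tree that is cheap to divide.

\begin{lemma}\label{split}
Let $T$ be a tree containing $r$, and let $S>0$ satisfy $|T|\leq kS$. We can sample $k$ closed walks from $r$ such
that (i) each has expected length at most $2S+\rho(T)/(kS)$, and (ii) each node $v$ of $T$ is reached by one of
them after expected time at most $D_v+S$.
\end{lemma}

\begin{lemma}\label{goodtree}
Given positive integers $t$ and $a$, we can efficiently find a tree $T$ containing $r$ with $|T|\leq(1+\e)kt$ and
\[
\Bigl(a+\frac{\rho(T)}{kt}\Bigr)\,n(T)\leq(1+\e)^2(a+t)\,N(t).
\]
\end{lemma}

\hrule
\begin{algorithm}\label{kmlpalg}
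Let $g=4.32$.
\begin{enumerate}[label=S\arabic*.,itemsep=0pt]
\item Draw $U$ uniformly from $[0,1)$ and set $t_j=\lceil g^{j+U}/\e\rceil$. Let $J$ be the first index with
$t_J\geq\Time$.
\item For $j=0,\ldots,J$, obtain $T_j$ from Lemma~\ref{goodtree} with $t=t_j$ and $a=t_j+t_{j+1}$.
\item Apply Lemma~\ref{split} to each $T_j$ independently, with $S=S_j:=(1+\e)t_j$. Vehicle $i$ follows the
$i$-th walk of $T_0,T_1,\ldots,T_J$ in this order.
\end{enumerate}
\end{algorithm}
\hrule

\paragraph{Analysis.}
We prove the two lemmas and then add up the costs of the rounds.

\begin{proof}[Proof of Lemma~\ref{split}]
Let $v_0=r,v_1,\ldots,v_{2|T|}=r$ be an Euler tour of the doubled tree, and give position $i$ the \emph{label}
$i-D_{v_i}$. A step from $u$ to $v$ raises the label by its regret $1+D_u-D_v\geq0$. Repeat the tour indefinitely,
adding $2kS$ to the labels in each new copy. Consecutive copies are joined by a step of length zero at $r$, which
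raises the label by $2kS-2|T|\geq0$.

Draw $\xi$ uniformly from $[0,2kS)$. Vehicle $i$ receives the stretch of this sequence whose labels lie in
$[\xi+2S(i-1),\,\xi+2Si)$. If the stretch is nonempty, the vehicle takes a shortest path to its first node, follows
it, and returns to $r$ by a shortest path. The $k$ stretches together contain exactly one copy of each position.

Fix a position, occupied by node $v$. Its vehicle arrives there by time $D_v$ plus the increase in label since the
start of the stretch. This increase is at most the distance of the label from the left end of the vehicle's
interval, which is uniform on $[0,2S)$. This proves (ii).

The stretches have total length at most $2|T|$. Modulo $2kS$, the intervals have $k$ equally spaced endpoints. An
endpoint that falls in a step from $u$ to $v$ accounts for at most $D_u+D_v$ of travel to and from $r$. This is zero
for the step between copies. Any other step contains $(1+D_u-D_v)/(2S)$ endpoints in expectation, and the two
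traversals of an edge together contain $1/S$. So the expected total length is at most $2|T|+\rho(T)/S$. Adding $2S$
to $\xi$ permutes the vehicles cyclically, so they all have the same expected length. This proves (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{goodtree}]
We try every value in $\{0,\ldots,n\}$ for $N=N(t)$ and keep the tree that minimizes the left-hand side. Consider the
correct value. Apply Theorem~\ref{treethm} to the subgraph induced by the nodes with $D_v\leq t$, with $B=kt$. Clients
have prize $a+t$ and other nodes have prize $0$. The tolls are $\nu_e=N\rho_e/(kt)\leq2N/k$, and the target is
$W=(a+t)(n-N)-Nt$.

Let $\Pc$ be the optimal routes up to time $t$. An edge traversed in the $i$-th time step has $\rho_e\leq2i-1$. So the
$\rho_e$ sum to at most $kt^2$ over $\Pc$, and $\val(\Pc)\geq W$. The tree returned therefore has
$\val(T)\geq W-2\e Nt$, which rearranges to
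\[
(a+t)\,n(T)+N\Bigl(a+\frac{\rho(T)}{kt}\Bigr)\leq2N(a+t+\e t)\leq2(1+\e)N(a+t).
\]
If $N=0$, then $n(T)=0$. Otherwise the product of the two terms on the left is at most $(1+\e)^2N^2(a+t)^2$, by the
AM--GM inequality. Divide by $N(a+t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kmlpthm}]
Fix $U$. Let $n_j\leq n(T_j)$ be the number of clients outside $T_0,\ldots,T_j$, with $n_{-1}=n$. We have $n_J=0$
because $N(t_J)=0$. Consider a client that first appears in $T_j$. The vehicle that serves it in round $j$ is
independent of the walks of the earlier rounds, so Lemma~\ref{split}(i) bounds the delay caused by each of these. The
expected cost is thus at most
\begin{align*}
&\sum_vD_v+\sum_{j=0}^J\Bigl[S_j(n_{j-1}-n_j)+\Bigl(2S_j+\frac{\rho(T_j)}{kS_j}\Bigr)n_j\Bigr]\\
&\qquad=\sum_vD_v+S_0n+\sum_{j=0}^J\Bigl(S_j+S_{j+1}+\frac{\rho(T_j)}{kS_j}\Bigr)n_j\\
&\qquad\leq\sum_vD_v+S_0n+(1+\e)^3\sum_{j\geq0}(2t_j+t_{j+1})N(t_j),
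\end{align*}
where the last step uses Lemma~\ref{goodtree}. For large $M$ we have $S_0n\leq\e\OPT$, and also
$t_{j+1}\leq(g+\e)t_j$. By \eqref{scales}, the expectation over $U$ is at most
$\sum_vD_v+\bigl(\frac{g+2}{\ln g}+O(\e)\bigr)\OPT$. Finally, $\frac{g+2}{\ln g}<4.3192$.
\end{proof}

\section{\boldmath An LP-rounding $3.49$-approximation algorithm for \mlp}\label{mlp}

\begin{theorem}\label{mlpthm}
There is a randomized polynomial-time $3.49$-approximation algorithm for \mlp.
\end{theorem}

The algorithm works in \emph{phases} and solves a separate LP for each. Let $m=\lceil1/\e\rceil+3$. A phase with
integer \emph{base} $A$ has time points $\tau_j=3^jA$ for $0\leq j\leq m$; set $\tau_j=0$ for $j<0$. A sequence of
\emph{waypoints} consists of nodes $s_0,\ldots,s_m$ such that $s_j$ is within distance $\tau_j-\tau_{j-1}$ of
$s_{j-1}$, where $s_j=r$ for $j<0$. Each such sequence defines an instance of \eqref{lp}.
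\begin{itemize}[itemsep=0pt]
\item The options are $0,\ldots,m+1$. Option $o\leq m$ stands for a latency in $(\tau_{o-1},\tau_o]$, and option $m+1$
for a larger latency. Write $q_{v,j}=\sum_{o>j}x_{v,o}$, so that $q_{v,j}=1$ for $j<0$.
\item There is a window $(a,j)$ whenever $0\leq j\leq m$ and $-3\leq a<j$. It has root $s_a$, budget $\tau_j-\tau_a$,
required nodes $s_{j-1}$ and $s_j$, and options $\{o:a<o\leq j\}$.
\item The objective is $\sum_v\Lambda_v$, where
\[
\Lambda_v=3.834\sum_{j=0}^{m-1}\tau_jq_{v,j}+243\,\tau_{m-1}q_{v,m-1}.
\]
\end{itemize}
This LP is always feasible, since every client can take option $m+1$. Suppose that $s_j$ is the position of the
optimal route at time $\tau_j$, for every $j$. The part of that route between times $\tau_a$ and $\tau_j$ is then a
valid walk for window $(a,j)$. For these waypoints we therefore have
\begin{equation}\label{phasebound}
\OPT_\Pc\leq3.834\sum_{j=0}^{m-1}\tau_jN(\tau_j)+243\,\tau_{m-1}N(\tau_{m-1}).
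\end{equation}

\hrule
\begin{algorithm}\label{mlpalg}
Draw $U$ uniformly from $[0,1)$ and $b$ uniformly from $\{0,\ldots,m-1\}$. Set $t_j=3^j\lceil3^U/\e\rceil$. Run phases
with bases $t_b,t_{b+m},t_{b+2m},\ldots$ until a phase with $\tau_m\geq\Time$ is complete, and then follow the fallback
route. A phase is run as follows.
\begin{enumerate}[label=R\arabic*.,itemsep=0pt]
\item Apply Lemma~\ref{lpsolve} to every sequence of waypoints. Keep the waypoints and the solution $(x,z)$ of least cost.
\item Choose a parity uniformly at random. Rounds $j\in\{0,\ldots,m\}$ of this parity are \emph{partial}, and the
others are \emph{full}.
\item For $j=0,\ldots,m$, do the following independently. If round $j$ is full, let $a=-1$. If it is partial, let
$a=j-2$ with probability $\frac58$ and $a=j-3$ otherwise. Draw a tree from the distribution $z$ of window $(a,j)$. Any
leftover probability goes to a shortest $s_{j-1}$--$s_j$ path. Traverse the tree from $s_{j-1}$ to $s_j$ using
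Lemma~\ref{walk}.
\item Return to $r$ by a shortest path.
\end{enumerate}
\end{algorithm}
\hrule

\paragraph{Analysis.}
The running time is polynomial because $m$ is constant. We bound the cost that one phase imposes on one client by
$(1+\e)\Lambda_v$ (Lemma~\ref{charge}), and then sum over the phases using \eqref{phasebound}.

Fix a phase and a client $v$, and write $q_j$ for $q_{v,j}$. The tree drawn from window $(a,j)$ misses $v$ with
probability at most $q_j+1-q_a$. So a full round misses $v$ with probability at most $q_j$, and a partial round with
probability at most $q_j+d_j$, where
\[
d_j=\tfrac58(1-q_{j-2})+\tfrac38(1-q_{j-3}).
\]
Note that $q_j+d_j\leq1$. Put $P_j=F_j=1$ for $j<0$, and for $j\geq0$ define
\begin{equation}\label{recur}
P_j=F_{j-1}(q_j+d_j),\qquad F_j=P_{j-1}q_j.
\end{equation}
By independence, the trees of rounds $0,\ldots,j$ all miss $v$ with probability at most $P_j$ if round $j$ is partial, and
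at most $F_j$ if it is full. The following inequality says that, after averaging over the parity, the partial rounds
lose almost nothing in coverage. Note that $47+45=92$.

\begin{lemma}\label{key}
$\displaystyle\sum_{j=0}^{m-1}3^j(47P_j+45F_j)\leq92.011\sum_{j=0}^{m-1}3^jq_j$.
\end{lemma}
\begin{proof}
Expand $P_j$ by \eqref{recur}, and move the term $3^j\cdot47F_{j-1}d_j$ to index $j-1$; this term is zero for $j=0$.
The left-hand side is then at most
\[
\sum_{j=0}^{m-1}3^j\bigl(47F_{j-1}q_j+45F_j+141F_jd_{j+1}\bigr)=\sum_{j=0}^{m-1}3^jq_j\Phi_j,
\qquad\Phi_j:=47F_{j-1}+P_{j-1}(45+141d_{j+1}).
\]
We show that $\Phi_j\leq92.011$. Write $q=q_{j-1}$, $u=q_{j-2}$ and $w=q_{j-3}$, so $0\leq q\leq u\leq w\leq1$. We have
$F_i\leq q_i$ for all $i$, and both $d_{j-1}$ and $d_{j-2}$ are at most $1-w$. Hence \eqref{recur} gives
\[
P_{j-1}\leq u(q+1-w),\qquad F_{j-1}\leq qw(u+1-w).
\]
Let $G=45+141d_{j+1}=45+141(1-u)+88.125(u-q)$. Then
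\[
\Phi_j\leq47qw(u+1-w)+u(q+1-w)G.
\]
For $w\geq u$, the derivative of the right-hand side with respect to $w$ is $47q(u+1-2w)-uG\leq47u(1-u)-uG\leq0$. So we
may set $w=u$. With $y=u-q\geq0$, this gives
\begin{align*}
\Phi_j&\leq u\Bigl[47(u-y)+(1-y)\bigl(45+141(1-u)+88.125y\bigr)\Bigr]\\
&=u\Bigl[186-94u-y\bigl(3.875+141(1-u)\bigr)-88.125y^2\Bigr]\\
&\leq u(186-94u)\ \leq\ \frac{186^2}{376}\ <\ 92.011.\qedhere
\end{align*}
\end{proof}

We now define the \emph{charge} of $v$ in a phase, ignoring visits to $v$ in other phases. It is the time spent in rounds
$3,\ldots,m$ before the first visit to $v$ in the phase, plus $80\tau_m$ if the phase does not visit $v$.

The extra term covers step R4 and rounds $0,1,2$ of the next phase. Indeed, step R4 takes time at most $\tau_m$. The next
phase has base $\tau_m$, so by Lemma~\ref{walk} its first three rounds take time at most
$3(1+\e)(1+3+9)\tau_m\leq78\tau_m$. After the last phase, the extra term covers the fallback route instead. Hence the
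latency of $v$ is at most the sum of its charges plus $78t_b$, where $78t_b$ covers the first three rounds of the first
phase.

\begin{lemma}\label{charge}
The expected charge of $v$ in a phase is at most $(1+\e)\Lambda_v$.
\end{lemma}
\begin{proof}
Fix the parity. Let $R_j=P_j$ and $h_j=\frac{11}{12}\tau_j$ if round $j$ is partial, and let $R_j=F_j$ and $h_j=\tau_j$ if
it is full. For $j\geq3$, the expected budget of the window in round $j$ is $h_j$, because
$1-\frac58\cdot\frac19-\frac38\cdot\frac1{27}=\frac{11}{12}$.

Suppose that the earlier trees of the phase miss $v$, and that round $j$ draws the tree $T$. By Lemma~\ref{walk}, the round
adds in expectation at most $|T|$ to the charge if $v\in T$, and at most $2|T|$ otherwise. So round $j\geq3$ contributes at
most
\[
(1+\e)R_{j-1}\,\E_a\Bigl[(\tau_j-\tau_a)\bigl(1+(q_j+1-q_a)\bigr)\Bigr]\leq(1+\e)h_j(R_{j-1}+R_j).
\]
The inequality holds because the first factor inside the expectation is nonincreasing in $a$ and the second is
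nondecreasing.

One of the rounds $m-1$ and $m$ is full, so $R_m\leq q_{m-1}$. The expected charge is therefore at most
\[
(1+\e)\Bigl[\sum_{j=0}^{m-1}(h_j+h_{j+1})R_j+81\tau_mq_{m-1}\Bigr].
\]
Now $h_j+h_{j+1}$ equals $\frac{47}{12}\tau_j$ if round $j$ is partial and $\frac{45}{12}\tau_j$ if it is full. Averaged over
the parity, the sum becomes $\frac1{24}\sum_{j=0}^{m-1}\tau_j(47P_j+45F_j)$. By Lemma~\ref{key} this is at most
$3.834\sum_{j=0}^{m-1}\tau_jq_j$. Since $81\tau_m=243\tau_{m-1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mlpthm}]
By Lemma~\ref{lpsolve}, the solution kept in step R1 costs at most the right-hand side of \eqref{phasebound}. Each $t_j$ occurs
among the points $\tau_0,\ldots,\tau_{m-1}$ of at most one phase. Over the choice of $b$, it is the point $\tau_{m-1}$ of a phase
with probability at most $1/m$. Also, $78t_b$ is bounded by a function of $\e$, so $78t_bn\leq\e\OPT$ for large $M$. By
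Lemma~\ref{charge} and \eqref{scales}, the expected cost is at most
\[
\e\OPT+(1+\e)\Bigl(3.834+\frac{243}m\Bigr)\E\sum_{j\geq0}t_jN(t_j)\leq\Bigl(\frac{3.834}{\ln3}+O(\e)\Bigr)\OPT.
\]
Finally, $3.834/\ln3<3.4899$.
\end{proof}

\begin{thebibliography}{99}\small\itemsep=0pt
\bibitem{AB} A.~Archer and A.~Blasiak. Improved approximation algorithms for the minimum latency problem via
prize-collecting strolls. In \emph{Proc.\ SODA}, 2010.
\bibitem{AK03} S.~Arora and G.~Karakostas. Approximation schemes for minimum latency problems.
\emph{SIAM J.\ Comput.}, 32, 2003.
\bibitem{AK06} S.~Arora and G.~Karakostas. A $2+\e$ approximation algorithm for the $k$-MST problem.
\emph{Math.\ Program.}, 107, 2006.
\bibitem{BFJ} J.~Bang-Jensen, A.~Frank, and B.~Jackson. Preserving and increasing local edge-connectivity in mixed
graphs. \emph{SIAM J.\ Discrete Math.}, 8, 1995.
\bibitem{BBFT} N.~Bansal, J.~Batra, M.~Farhadi, and P.~Tetali. Improved approximations for min sum vertex cover and
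generalized min sum set cover. In \emph{Proc.\ SODA}, 2021.
\bibitem{Blum} A.~Blum, P.~Chalasani, D.~Coppersmith, W.~Pulleyblank, P.~Raghavan, and M.~Sudan. The minimum latency
problem. In \emph{Proc.\ STOC}, 1994.
\bibitem{CS} D.~Chakrabarty and C.~Swamy. Facility location with client latencies: linear-programming based techniques
for minimum-latency problems. In \emph{Proc.\ IPCO}, 2011.
\bibitem{CGRT} K.~Chaudhuri, B.~Godfrey, S.~Rao, and K.~Talwar. Paths, trees, and minimum latency tours. In
\emph{Proc.\ FOCS}, 2003.
\bibitem{CK} C.~Chekuri and A.~Kumar. Maximum coverage problem with group budget constraints and applications. In
\emph{Proc.\ APPROX}, 2004.
\bibitem{Din} W.~Dinkelbach. On nonlinear fractional programming. \emph{Management Sci.}, 13, 1967.
\bibitem{FHR} J.~Fakcharoenphol, C.~Harrelson, and S.~Rao. The $k$-traveling repairmen problem.
\emph{ACM Trans.\ Algorithms}, 3, 2007.
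\bibitem{FS} Z.~Friggstad and C.~Swamy. Approximation algorithms for regret-bounded vehicle routing and applications to
distance-constrained vehicle routing. In \emph{Proc.\ STOC}, 2014.
\bibitem{GK} M.~Goemans and J.~Kleinberg. An improved approximation ratio for the minimum latency problem.
\emph{Math.\ Program.}, 82, 1998.
\bibitem{GHK} S.~M.~Griesbach, F.~Hommelsheim, and M.~Klimm. Approximation algorithms for discounted graph search with
norm objectives. arXiv:2607.11301, 2026.
\bibitem{HR} M.~Haimovich and A.~H.~G.~Rinnooy Kan. Bounds and heuristics for capacitated routing problems.
\emph{Math.\ Oper.\ Res.}, 10, 1985.
\bibitem{PS} I.~Post and C.~Swamy. Linear-programming based approximation algorithms for multi-vehicle minimum latency
problems. In \emph{Proc.\ SODA}, 2015. Theorem numbers refer to arXiv:1411.4573.
\bibitem{Sitters} R.~Sitters. Polynomial time approximation schemes for the traveling repairman and other minimum latency
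problems. \emph{SIAM J.\ Comput.}, 50, 2021.
\bibitem{SD} D.~Skachkov and Y.~Dorn. An efficient polynomial-time approximation scheme for the weighted Euclidean minimum
latency problem in fixed dimension. arXiv:2611.15425, 2026.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{trim}}\label{app-trim}
If $|T'|\leq B'$, return $T'$. Otherwise let $\phi=(B'-|T|)/(|T'|-|T|)$, which lies in $(0,1)$. Since
$\score(T')\geq\score(T)$, we have
\begin{equation}\label{fraction}
\phi\bigl(\val(T')-\val(T)\bigr)\geq\lambda(B'-|T|)=W'-\val(T).
\end{equation}
We will add about a $\phi$ fraction of $T'$ to $T$.

Root $T'$ at $r$ and split it into pieces. The \emph{size} of a piece is the number of its edges outside $T$. Its
\emph{gain} is the prize of the nodes outside $T$ whose parent edge lies in the piece, minus the tolls of its edges outside
$T$. A piece of size zero has gain zero. At most $2L$ edges of $T$ are missing from $T'$, so the total size $\Sigma$ and the
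total gain $\Gamma$ satisfy
\[
\Sigma\leq|T'|-|T|+2L,\qquad\Gamma\geq\val(T')-\val(T)-2L\bar\nu.
\]
If $\Gamma\leq0$, then $\val(T)\geq W'-2L\bar\nu$, and we return $T$.

Otherwise, sort the pieces of positive size by decreasing gain per unit size, and take the shortest prefix of total size at
least $\phi\Sigma$. Its size is at most $\phi\Sigma+2L\leq B'-|T|+4L$. Its gain is at least $\phi\Gamma$, which by
\eqref{fraction} is at least $W'-\val(T)-2L\bar\nu$. The union of $T$ and the chosen pieces therefore has at most $B'+4L$
edges and value at least $W'-2L\bar\nu$.

The chosen pieces are edge-disjoint, and all but one have at least $L$ edges. So there are $O(1/\e)$ of them, and the union has
$O(1/\e)$ components. Take a spanning forest of the union and connect it by \eqref{connect}, adding $O(\delta/\e)$ edges. Both
$L$ and $\delta/\e$ are $O(\e B)$, so the resulting tree satisfies the lemma.\qed

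\section{Proof of Lemma~\ref{lpsolve}}\label{app-lp}
The dual of (LP$_\Tc$) maximizes $\sum_v\alpha_v-\sum_\omega\beta_\omega$ subject to $\beta,\theta\geq0$ and
\[
\alpha_v\leq\kappa_o+\sum_{\omega:\,o\in\Oc_\omega}\theta_{v,\omega}\quad\forall v,o,
\qquad\qquad
\sum_{v\in T}\theta_{v,\omega}\leq\beta_\omega\quad\forall\omega,\ T\in\Tc_\omega.
\]
For a rational $\Theta$, run the ellipsoid method on these constraints together with the requirement that the objective be at
least $\Theta$. All constraints except the tree constraints are checked directly. For each window $\omega$, call
Theorem~\ref{treethm} with root $r_\omega$, budget $B_\omega$, required set $Z_\omega$, prizes $\theta_{\cdot,\omega}$ and no
tolls. The target is $W=\beta_\omega+1/Q$, where $Q$ is a common denominator of the coordinates of the current point.

If a tree is returned, it gives a violated constraint. If every call fails, then no walk in any $\Pc_\omega$ has prize greater
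than $\beta_\omega$. The point is then feasible for the dual of \eqref{lp}, so $\Theta\leq\OPT_\Pc$, and we stop.

Thus each run has one of two outcomes. Either it certifies that $\Theta\leq\OPT_\Pc$, or it finds polynomially many tree
constraints that force the dual objective below $\Theta$. In the second case, (LP$_\Tc$) restricted to these trees is feasible
and has value below $\Theta$, by duality.

Binary search on $\Theta$, starting from the interval $[0,n\max_o\kappa_o+1]$, gives a restricted LP whose value exceeds $\OPT_\Pc$
by less than any prescribed inverse-exponential amount. Both LPs have polynomially many rows and constraint coefficients in
$\{0,\pm1\}$, so their optimal values are rationals with an a priori polynomial bound on their bit length. At sufficient precision
the restricted LP therefore has value at most $\OPT_\Pc$, and we solve it directly.\qed

\end{document}
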